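\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\D}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Failure of the inviscid limit in $L^p$]{Unbounded velocities in Prandtl boundary layers and failure of the inviscid limit in $L^p$}
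\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
This paper concerns the vanishing viscosity limit for the three-dimensional Navier--Stokes equations in a circular pipe with a no-slip wall. We show that the limit can fail in $L^p$ for a finite $p$, although the fluid starts from rest, the force is smooth and independent of the viscosity, and the Euler solution is smooth. For a generic force, the $L^p$ norm of the velocity grows like a negative power of the viscosity along a sequence. We also show that every swirling shear layer, monotonic or not, is driven to such velocities by a force smaller than any power of the viscosity. The proof couples the centrifugal instability with an exact self-focusing solution of the hydrostatic two-stream equations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

It is an old question whether a slightly viscous flow along a wall stays close to the inviscid flow with the same data. We study it for the Navier--Stokes equations
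\begin{equation}\label{NS}
\D_t\bu^\nu+\bu^\nu\cdot\nabla\bu^\nu+\nabla P^\nu=\nu\Delta\bu^\nu+f,\qquad \dv\bu^\nu=0,\qquad \bu^\nu|_{r=1}=0,
\end{equation}
in the periodic pipe $\Omega=\{r<1\}\times\TT$. Here $(r,\theta,z)$ are cylindrical coordinates and $\TT=\RR/2\pi\mathbb Z$. Let $\bu^0$ be the solution of the Euler equations, tangent to the wall, with the same force and initial data. Prandtl's theory predicts that
\begin{equation}\label{expansion}
\bu^\nu=\bu^0+\bu_p(t,\theta,z,Y)+(\sqrt\nu)^\gamma\tilde\bu^\nu,\qquad Y=\frac{1-r}{\sqrt\nu},
\end{equation}
with a profile $\bu_p$ that decays in $Y$, a bounded remainder $\tilde\bu^\nu$, and some $\gamma>0$. For smooth data this raises two questions:
\begin{itemize}
\item does $\bu^\nu$ converge to $\bu^0$ in $L^p$ for finite $p$?
\item if \eqref{expansion} fails, how large can the error be?
\end{itemize}

The convergence is uniform when there is no wall \cite{K72}, or when the fluid may slip along it \cite{MR}. For a flat no-slip wall, the expansion holds for analytic data \cite{SC}, for vorticity supported away from the wall \cite{M}, and for Gevrey perturbations of concave shear layers \cite{GMM}. Kato \cite{K84} characterized convergence in $L^2$ by the vanishing of the dissipation near the wall.

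In the other direction, Grenier \cite{G} amplified perturbations of size $\nu^N$ to size $\nu^{1/4}$. Guo and Nguyen \cite{GuN} used the ill-posedness theorem of G\'erard-Varet and Dormy \cite{GD} to exclude Sobolev bounds on the remainder for every $\gamma>0$, and left open how large the remainder becomes. Grenier and Nguyen \cite{GrN} reached an error of order one in $L^\infty$, using a force of size $\nu^N$; see also Bian and Grenier \cite{BG}. As is pointed out in \cite{GrN}, this does not exclude convergence in $L^p$ for any finite $p$. None of these constructions produces a large velocity. A uniform bound on the velocity, which is a hypothesis of criteria such as \cite{CEIV}, would make convergence in $L^2$ and in $L^p$ equivalent for all $2<p<\infty$. We show that there is no such bound, and that the answer to the first question is negative for large $p$.

\medskip

Fix $T>0$. Let $\mathfrak F$ be the Fr\'echet space of forces $f\in C^\infty([0,T]\times\overline\Omega;\RR^3)$ that vanish to infinite order at $t=0$. For $f\in\mathfrak F$ and zero initial data, all compatibility conditions hold. The Euler solution is then smooth for a positive time, and on the whole of $[0,T]$ if $f$ is small \cite{T}.

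\begin{definition}[Inviscid limit in $L^p$]\label{def-limit}
We say that {\bf the inviscid limit holds in $L^p$} for $f\in\mathfrak F$ if, for some $T'\in(0,T]$, there are Leray--Hopf solutions $\bu^\nu$ of \eqref{NS} with zero initial data that converge to $\bu^0$ in $L^p((0,T')\times\Omega)$ as $\nu\to0$.
\end{definition}

\begin{theorem}[No inviscid limit in $L^p$]\label{theo-limit}
There are absolute constants $p_0<\infty$ and $\gamma_0>0$, and a dense $G_\delta$ subset of $\mathfrak F$, with the following property. For every $f$ in this set, every $T'\in(0,T]$, every $p\in[p_0,\infty]$, and every choice of Leray--Hopf solutions with zero initial data,
$$
\limsup_{\nu\to0}\ \nu^{\gamma_0}\|\bu^\nu\|_{L^p((0,T')\times\Omega)}=+\infty .
$$
In particular, the inviscid limit does not hold in $L^p$ for $f$. The growth takes place while the solutions are still smooth and unique.
\end{theorem}

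The force here does not depend on $\nu$, and it can be taken arbitrarily small. Convergence in $L^\infty_tL^p_x$ fails a fortiori.

\medskip

We turn to the second question. The shear flows of the pipe are the \emph{circular flows}. They have initial data $ra_0(r)e_\theta$ and force $f^0=ra_1(t,r)e_\theta$, where $a_0,a_1$ are smooth and even in $r$. The Euler solution is $B^0e_\theta$ with $B^0=r(a_0+\int_0^ta_1)$. The Navier--Stokes solution is $B^\nu(t,r)e_\theta$, where $B^\nu$ solves a heat equation. It satisfies \eqref{expansion} with $\gamma=1$; see Lemma \ref{lem-base}.

\begin{definition}[Negligible families]\label{def-negl}
A family of smooth functions indexed by $\nu$ is {\bf negligible} if the functions and each of their derivatives are $O(\nu^k)$ in the sup norm, for every $k$.
\end{definition}

\begin{theorem}[No bounded expansions]\label{theo-growth}
Take any circular flow, and any $t_*\in(0,T)$ with $B^0(t_*,1)\neq0$. There are times $t_\nu<t_*$ tending to $t_*$, and a negligible family $f^\nu\in\mathfrak F$, such that for all small $\nu$ the problem \eqref{NS}, with the same initial data and with force $f^0+f^\nu$, has a solution $\bu^\nu$ that is smooth for $0<t\le t_\nu$. This solution equals $B^\nu e_\theta$ for $t\le t_*/2$, and also outside a layer of width $O(\sqrt\nu)$ along the wall. Moreover,
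$$
\lim_{\nu\to0}\ \nu^{\gamma_0}\|\bu^\nu\|_{L^{p_0}((0,t_\nu)\times\Omega)}=+\infty .
$$
\end{theorem}

Thus \eqref{expansion} fails even for some negative $\gamma$, and it cannot be repaired by adding finitely many bounded sublayers. Unlike the results of \cite{G,GuN,GrN}, the theorem requires no critical point and no inflection point. It applies, for instance, to the monotonic concave layer created by stopping the wall under a rigid rotation.

\medskip

The construction has two stages. The first uses the centrifugal instability of G\"ortler \cite{Go}, whose growth rate is almost independent of the wave number for short waves \cite{Ba}. It therefore amplifies a prescribed profile in $z$ without changing its shape. We prescribe a smoothed square wave, and obtain a stack of thin streams with two alternating velocities. In the second stage a long Kelvin--Helmholtz wave grows on this stack. It obeys the shallow water system with negative gravity, and we choose a solution that leaves the constant state at time $-\infty$ and has unbounded velocity at a finite time. The main point is that the linearized equations can be solved with a loss that is only polynomial in the time left before the singularity. This allows us to follow the wave until the velocity has gained a power of $\nu^{-1}$.

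Several tools are borrowed. The use of approximate solutions of high order comes from \cite{G}. Small forces are used in \cite{GrN}, and forced constructions of singular flows appear in \cite{CM}. The description by material sheets is due to Zakharov \cite{Z}; see also \cite{Br}. The reduction of two streams to one shallow water system goes back to Ovsyannikov \cite{O}, and the invariant in Lemma \ref{lem-V} belongs to the theory of Benney's equations \cite{Be,Z}. Solutions that leave a constant state were obtained from ring potentials in the hodograph plane by Trubnikov and Zhdanov \cite{TZ}. We add a point charge to keep the density away from zero.

\medskip

Our results do not decide the case $p=2$. The exponent $p_0$ given by the proof is large, and we have not computed it. The proof uses the third dimension and the curvature of the wall. It also uses the force, which absorbs the error of the approximation, so we make no claim about unforced flows.

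\section{A self-focusing wave}\label{sec-wave}

In this section we construct a singular solution of
\begin{equation}\label{SW}
\D_sU+U\D_xU-\D_x\rho=0,\qquad \D_s\rho+\D_x(\rho U)=0,\qquad s<0,\quad x\in\TT .
\end{equation}
All constants in this section are absolute. We write
$$
b=\sqrt\rho,\qquad \zeta=U/2,\qquad w(s)=\min(1,|s|),\qquad \Gamma=\{(b,\zeta):b\ge c_0(1+|\zeta|)\},
$$
where $c_0>0$ is small. A \emph{symbol of order $k$} is a smooth function $F$ on $\Gamma$ with $|\D^\alpha F|\le C_\alpha b^{k-|\alpha|}$ for all $\alpha$.

\begin{proposition}\label{prop-wave}
There is a smooth solution of \eqref{SW} with $(b,\zeta)\in\Gamma$ and $b\le Cw^{-1/5}$, such that every symbol $F$ of order $k\ge0$ satisfies
\begin{equation}\label{symbol}
\big|\D_s^i\D_x^l\big(F(b,\zeta)-F(1,0)\big)\big|\le C_{i,l,F}\,e^{s}\,b^{k+5i+4l},\qquad i,l\ge0.
\end{equation}
For each $s\in[-1,0)$ there is a point $x$ at which $U=0$ and $b\ge c|s|^{-1/5}$.
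\end{proposition}

\begin{proof}
We use the hodograph transformation. For a function $\phi$ on the half-plane $b>0$, put
$$
\Theta[\phi]=2\zeta\,d\phi+b(\phi_\zeta\,db-\phi_b\,d\zeta),\qquad \Delta_5\phi=\phi_{bb}+\frac3b\phi_b+\phi_{\zeta\zeta}.
$$
Then $d\Theta[\phi]=-b\,\Delta_5\phi\;db\wedge d\zeta$. The operator $\Delta_5$ is the Laplacian of $\RR^4\times\RR$ on functions that are radial in the first factor. Suppose that $(U,\rho)\mapsto(s,x)$ is a local diffeomorphism, and let $F,G$ be the two left-hand sides of \eqref{SW} for its inverse. Inverting the Jacobian matrix gives
\begin{equation}\label{hodo}
dx-\Theta[s]=(x_Us_\rho-x_\rho s_U)\,(G\,dU-F\,d\rho).
\end{equation}
We therefore look for $s$ with $\Delta_5s=0$, and define $x$ by $dx=\Theta[s]$. The Jacobian in \eqref{hodo} is then $-|\nabla s|^2/4$, where $\nabla=(\D_b,\D_\zeta)$.

Let $R^2=b^2+\zeta^2$, and let $d\omega$ be the uniform probability measure on the unit sphere $S^3\subset\RR^4$. Define
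$$
\Psi(b,\zeta)=\int_{S^3}(R^2+1-2b\,\omega_1)^{-3/2}\,d\omega,\qquad \Phi=\Psi-R^{-3}.
$$
Up to a constant factor, $\Psi$ is the Newtonian potential of $S^3\times\{0\}$ in $\RR^5$. Hence $\Delta_5\Phi=0$ in the half-plane, away from the \emph{pole} $(1,0)$. We also have the inversion identity $\Psi(b,\zeta)=R^{-3}\Psi(b/R^2,\zeta/R^2)$.

We first check that $\Phi$ has no critical point with $b>0$. At fixed $R$, the function $\Psi$ is even and strictly convex in $b$. So the angular derivative of $\Phi$ is nonzero when $\zeta\ne0$. Next, $|\cdot|^{-3}$ is strictly subharmonic in $\RR^4\setminus\{0\}$. Thus $\D_b\Psi(b,0)>0$ and $\Psi(b,0)>1$ for $0<b<1$, and $\D_b\Phi(b,0)>0$ there. For $b>1$ we have $\Phi(b,0)=b^{-3}(\Psi(1/b,0)-1)$, which is positive and has negative derivative.

Near the origin $\Psi$ is even and harmonic, and $\Psi(0,\zeta)=(1+\zeta^2)^{-3/2}$. This determines its quadratic part. By inversion,
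\begin{equation}\label{infty}
\Phi=\tfrac38(b^2-4\zeta^2)R^{-7}+O(R^{-7})\qquad\mbox{as }R\to\infty,
\end{equation}
with the corresponding expansions of all derivatives. The leading term is homogeneous of degree $-5$ and has no critical point. Moreover $\Phi<0$ on the axis $b=0$ and near the origin. Hence $\cD=\{\Phi>0\}$, with the pole removed, is contained in $\Gamma$ if $c_0$ is small. On $\cD$, outside a neighborhood of the pole,
\begin{equation}\label{far}
|\D^\alpha\Phi|\le C_\alpha b^{-5-|\alpha|},\qquad |\nabla\Phi|\ge cb^{-6}.
\end{equation}
Let $\mathsf d$ be the minimum of $1$ and the distance to the pole. Near the pole, $\Phi$ is a multiple of a fundamental solution of the planar operator $\Delta_5$. So $\Phi=-\Phi_1\log\mathsf d+\Phi_2$, with $\Phi_1,\Phi_2$ analytic and $\Phi_1(1,0)>0$; see \cite[Chapter 5]{Ga}. We set $s=-\Phi/\Phi_1(1,0)$. Then $e^s$ is comparable to $\mathsf d$ on $\cD$, and near the pole
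\begin{equation}\label{near}
\nabla s=\nabla\log\mathsf d+O(|\log\mathsf d|),\qquad |\D^\alpha s|\le C_\alpha\mathsf d^{-|\alpha|}\quad(|\alpha|\ge1).
\end{equation}

By \eqref{near}, the closed form $\Theta[s]$ has period $-2\pi$ around the pole. It defines a map $x:\cD\to\TT$. The map $(s,x):\cD\to(-\infty,0)\times\TT$ is a proper local diffeomorphism, hence a covering. For very negative $s$, the level set is a single closed curve around the pole, along which $x$ is monotonic and changes by $2\pi$. The covering thus has one sheet, and its inverse solves \eqref{SW}.

In the hodograph plane,
$$
\D_x=\frac{s_\zeta\D_b-s_b\D_\zeta}{b|\nabla s|^2},\qquad \D_s=\frac{\nabla s\cdot\nabla}{|\nabla s|^2}-2\zeta\,\D_x .
$$
By \eqref{far}, away from the pole the coefficients of these vector fields satisfy symbol bounds of order $5$ and $6$ respectively. By \eqref{near}, their derivatives of order $\alpha$ are $O(\mathsf d^{1-|\alpha|})$ near the pole. This gives \eqref{symbol}. The upper bound on $b$ follows from \eqref{far}. The lower bound follows from \eqref{infty} on the ray $\zeta=0$, $b>1$.
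\end{proof}

A smooth velocity profile contains all the velocities between those of the two streams. The next lemma shows that none of the intermediate streams forms a shock. For $|\beta|\le2$, define
\begin{equation}\label{def-V}
V(\beta;s,x)=U+\frac{2\beta\rho}{S},\qquad S=E+\sqrt{E^2+4\beta^2\rho},\qquad E=1-\beta^2+\beta U .
\end{equation}

\begin{lemma}\label{lem-V}
The function $V$ is smooth and solves $\D_sV+V\D_xV=\D_x\rho$. The function $S$ is comparable to $1+|\beta|b$, and $\D_\beta V$ is comparable to $b^2/S^2$; in particular $\D_\beta V\ge c$. Moreover,
\begin{equation}\label{V-bounds}
|\D_{s,x}^\alpha\D_\beta^l(V-\beta)|\le C_{\alpha,l}\,e^sw^{-1-|\alpha|-l},\qquad |\D_xV|\le C_0\,e^s/w .
\end{equation}
If $\beta_+\beta_-=-1$, then $V_\pm=V(\beta_\pm)$ and $\theta_\pm=\frac{\beta_\pm^2}{1+\beta_\pm^2}\,\D_\beta V(\beta_\pm)$ satisfy, with $\lambda=\beta_++\beta_-$,
\begin{equation}\label{identities}
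\begin{gathered}
\theta_++\theta_-=1,\qquad \theta_+V_++\theta_-V_-=\lambda,\\
V_++V_--\lambda=U,\qquad (V_+-\lambda)(\lambda-V_-)=\rho .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
On $\Gamma$, either $|\beta|b$ is small and $E$ is close to $1$, or $|\beta|b\ge c$ and $|E|\le C|\beta|b$. In both cases $S$ and $|(E,\beta b)|$ are comparable to $1+|\beta|b$. The quotient $(V-U)/b=2\beta b/S$ is homogeneous of degree zero in $(E,\beta b)$, and
$$
|\D_{b,\zeta}^\alpha\D_\beta^l(E,\beta b)|\le C(1+|\beta|b)\,b^{l-|\alpha|}.
$$
Hence $\D_\beta^lV$ is a symbol of order $1+l$, uniformly in $\beta$. At the pole $V=\beta$. So \eqref{V-bounds} follows from \eqref{symbol} and $b^5\le C/w$.

For $\beta\neq0$, the function $G=V-U$ is the root of
\begin{equation}\label{Benney}
U+G-\rho/G=\beta-1/\beta
\end{equation}
that has the sign of $\beta$. Let $D=\D_s+V\D_x$. By \eqref{SW}, $DU=GU_x+\rho_x$ and $D\rho=G\rho_x-\rho U_x$. Applying $D$ to \eqref{Benney} gives $DG=-GU_x$, and so $DV=\rho_x$. Applying $\D_\beta$ gives
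$$
\D_\beta V=\frac{1+\beta^2}{\beta^2}\,\frac{G^2}{G^2+\rho}=\frac{4\rho(1+\beta^2)}{4\rho\beta^2+S^2}.
$$
Both conclusions extend to $\beta=0$ by continuity. Finally, $G_\pm=V_\pm-U$ are the two roots of $G^2+(U-\lambda)G-\rho=0$. Thus $G_+G_-=-\rho$, $G_++G_-=\lambda-U$, and $\theta_\pm=\pm G_\pm/(G_+-G_-)$. This gives \eqref{identities}.
\end{proof}

\section{The linearized problem}\label{sec-linear}

From now on all functions are families indexed by small $\nu$. We set
$$
\Lambda=\log(1/\nu),\qquad \kappa=\nu^{1/100},\qquad \delta=\sqrt\nu=\kappa^{50}.
$$
We write $F\lesssim G$ if $F\le\Lambda^CG$ for small $\nu$. Here $C$ may depend on anything but $\nu$, including the number of derivatives being estimated. Let $\e$ be a positive power of $\nu$, to be fixed in Section \ref{sec-growth}. The letter $N$ denotes absolute constants, which do not depend on that power.

The streams are indexed by a label $a\in\TT$, and $\av{\cdot}$ is the average in $a$. Let $I_+=[-1,1]$ and $I_-=I_++\pi$. Fix a smooth, even, $\pi$-periodic function $\varphi$ with values in $[0,1]$, equal to $0$ on $[-\frac12,\frac12]$ and to $1$ outside $I_+\cup I_-$. The initial thickness of the streams is
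$$
m(a)=\kappa^{\varphi(a)}/\av{\kappa^\varphi}.
$$
The functions $m$ and $\kappa/m$, and all their derivatives, are $\lesssim1$. Outside $I_+\cup I_-$ we have $m\le C\kappa$. We put
$$
\av{F}_I=\frac1{2\pi}\int_{I_+\cup I_-}Fm\,da .
$$
Let $\Pi$ be the average in $x$, and let $\D_x^{-1}F$ be the primitive of $(1-\Pi)F$ with zero average.

The leading part of our problem will be the system $\cF_0(X)=0$, where $X=(v,q,j,P,g)$ and
\begin{equation}\label{model}
\cF_0(X)=\begin{pmatrix}
\D_sv+v\D_xv+\D_xP\\
\D_sq+v\D_xq+g\\
\D_sj+v\D_xj+\D_xv\\
(1-\Pi)\av{e^jv}_I\\
\Pi\av{e^jq}_I
\end{pmatrix}.
\end{equation}
The functions $v,q,j$ depend on $(s,x,y,a)$, the function $P$ on $(s,x,y)$, and $g$ on $(s,y)$. The variable $y$ is a parameter here. All unknowns and sources are even in $a$.

Let $\beta(a)$ and $j^\infty(a)$ be even functions that are constant on each of $I_\pm$. We assume that $|\beta|\le2$, $|j^\infty|\le1$, that all their derivatives are $\lesssim1$, and that
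\begin{equation}\label{normal}
\alpha_\pm^\infty:=\frac1{2\pi}\int_{I_\pm}me^{j^\infty}da\to\frac12\quad\mbox{as }\nu\to0,\qquad
\beta|_{I_\pm}=\beta_\pm:=\pm\Big(\frac{\alpha^\infty_\pm}{\alpha^\infty_\mp}\Big)^{1/2}.
\end{equation}
Define $X^\infty=(\beta,0,j^\infty,0,0)$ and
$$
X^0=(v^0,0,j^0,1-\rho,0),\qquad v^0=V(\beta(a)),\qquad j^0=j^\infty+\log\D_\beta V(\beta(a)).
$$
Then $\cF_0(X^\infty)=\cF_0(X^0)=0$. For $X^0$, the first equation is in Lemma \ref{lem-V}, and the third is its derivative in $\beta$. The fourth follows from \eqref{identities}, which gives $\av{e^{j^0}}_I=n$ and $\av{e^{j^0}v^0}_I=n\lambda$ with the constant $n=\alpha_+^\infty+\alpha_-^\infty$.

Fix $M=\max(C_0,4)$, with $C_0$ from \eqref{V-bounds}. Let $\cS$ be the class of smooth families on $\{s\le-\e,\ x\in\TT,\ |y|\le2\Lambda,\ a\in\TT\}$ such that
$$
|\D_x^k\D_{s,y,a}^\alpha F|\lesssim w(s)^{-Mk}\e^{-2M|\alpha|}\qquad\mbox{for all }k,\alpha,
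$$
and let $\cS_0=e^{s/2}\cS$. The class $\cS$ is an algebra and $\cS_0$ is an ideal in it. Both are preserved by $\Pi$, by $\D_x^{-1}$ and by integration in $a$, and a derivative costs at most a factor $\e^{-2M}$. The operator $\int_{-\infty}^s$ preserves $\cS_0$. By Section \ref{sec-wave},
\begin{equation}\label{X0}
X^0-X^\infty\in\e^{-N}\cS_0,\qquad e^{\pm j^0}-e^{\pm j^\infty}\in\e^{-N}\cS_0 .
\end{equation}

\begin{proposition}\label{prop-linear}
Let $\cL$ be the linearization of $\cF_0$ at $X^0$. Let $R=(R_1,\dots,R_5)\in\cS_0$, where $R_4$ is independent of $a$ with $\Pi R_4=0$, and $R_5$ is independent of $(x,a)$. Then $\cL\dot X=R$ has a solution $\dot X\in\e^{-N}\cS_0$.
\end{proposition}

The Cauchy problem for $\cL$ is ill-posed, but we only need one solution that decays as $s\to-\infty$. What matters is that a derivative of $\dot X$ costs no more than a derivative of $R$, so that the proposition can be iterated. We need two lemmas.

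\begin{lemma}\label{lem-transport}
If $F\in\cS_0$, then $(\D_s+v^0\D_x)\phi=F$ has a unique solution that tends to zero uniformly as $s\to-\infty$, and $\phi\in\cS_0$.
\end{lemma}

\begin{proof}
Existence, uniqueness and the bound on $\phi$ follow by integration along characteristics. Let $\phi_{k,l}=\D_x^k\D_a^l\phi$. Then $(\D_s+v^0\D_x+k\D_xv^0)\phi_{k,l}$ is the sum of $\D_x^k\D_a^lF$ and of multiples of
$$
\D_x^i\D_a^{i'}v^0\;\phi_{k+1-i,\,l-i'},\qquad i\ge2\ \mbox{ or }\ i'\ge1 .
$$
We argue by induction on $l$, and for fixed $l$ on $k$. By \eqref{V-bounds} and $M\ge4$, all these terms are $\lesssim e^{s/2}w^{-Mk}\e^{-2Ml}$. The integrating factor between times $s'<s$ is at most $C_k(w(s')/w(s))^{C_0k}$. Since $M\ge C_0$, we have
$$
\big(w(s')/w(s)\big)^{C_0k}\,w(s')^{-Mk}\le w(s)^{-Mk},
$$
and the bound on $\phi_{k,l}$ follows. Derivatives in $y$ commute with the equation. Derivatives in $s$ are read off from it.
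\end{proof}

\begin{lemma}\label{lem-elliptic}
If $F,G\in\cS_0$ are independent of $a$, the system
\begin{equation}\label{lin-SW}
\D_s\dot U+\D_x(U\dot U-\dot\rho)=F,\qquad \D_s\dot\rho+\D_x(\rho\dot U+U\dot\rho)=G
\end{equation}
has a solution in $\e^{-N}\cS_0$.
\end{lemma}

\begin{proof}
The construction is linear and independent of $y$, so we may ignore derivatives in $y$. Using Seeley's extension operator \cite{S} in $s$, at scale $\e^{2M}$, we extend $F,G$ with the same bounds so that they vanish for $s\ge-3\e/4$.

Perturb the hodograph map $(s,x)$ in a direction $(\dot s,\dot x)$. Its inverse changes to first order by
\begin{equation}\label{back}
(\dot U,\dot\rho)=-(\dot s\,\D_s+\dot x\,\D_x)(U,\rho).
\end{equation}
Linearizing \eqref{hodo} shows that \eqref{back} solves \eqref{lin-SW} if
\begin{equation}\label{lin-hodo}
d\dot x-\Theta[\dot s]=H,\qquad H=H_1\,db+H_2\,d\zeta:=-\tfrac14|\nabla s|^2(G\,dU-F\,d\rho).
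\end{equation}
We extend $H$ by zero outside $\cD$. It is supported in $\Gamma_\e=\Gamma\cap\{b\le C\e^{-1/5}\}$. Since $e^s$ is comparable to $\mathsf d$, we have
$$
|H|+\mathsf d\,|\nabla H|\lesssim\e^{-N}\mathsf d^{-3/2}.
$$
In particular $H$ is integrable. Let $\dot s$ be the Newtonian potential in $\RR^5$ that solves
$$
\Delta_5\dot s=b^{-1}(\D_bH_2-\D_\zeta H_1)
$$
in the sense of distributions. After an integration by parts, the kernel acting on $H$ has a singularity of order $4$ in $\RR^5$. Integration over the three angles leaves a singularity of order $1$ in the $(b,\zeta)$ plane. In the plane, $|\cdot|^{-1}*|\cdot|^{-3/2}=C|\cdot|^{-1/2}$. Hence $|\dot s|\lesssim\e^{-N}\mathsf d^{-1/2}$. The interior gradient estimate on balls of radius $\mathsf d/2$ then gives $|\nabla\dot s|\lesssim\e^{-N}\mathsf d^{-3/2}$.

The form $H+\Theta[\dot s]$ is closed, as a distribution, on the whole half-plane including the pole. It therefore has a single-valued primitive $\dot x$, smooth away from the pole, which we normalize by $\dot x(2,0)=0$. Integration along paths gives $|\dot x|\lesssim\e^{-N}\mathsf d^{-1/2}$ on $\Gamma_\e$. By \eqref{back} and \eqref{symbol}, the solution $W=(\dot U,\dot\rho)$ satisfies
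\begin{equation}\label{sup}
|W|\lesssim\e^{-N}e^{s/2}\qquad\mbox{for }s\le-\e/2 .
\end{equation}

To estimate derivatives, let $\phi_1,\phi_2$ have compact support in $s$, and put
$$
F_1=\D_s\phi_1+U\D_x\phi_1-\D_x\phi_2,\qquad F_2=\D_s\phi_2+U\D_x\phi_2+\rho\D_x\phi_1 .
$$
The integral of the Jacobian of $(\phi_1,\phi_2)$ vanishes, so
$$
\iint\rho|\D_x\phi_1|^2+|\D_x\phi_2|^2=\iint F_2\,\D_x\phi_1-F_1\,\D_x\phi_2 .
$$
Recall that $\rho\ge c_0^2$. Fix $s_0\le-\e$ and let $w_0=w(s_0)$. Let $\|\cdot\|_k$ be the $L^2$ norm on $\{|s-s_0|\le(1+2^{-k})w_0/4\}\times\TT$. We apply the identity to $\D_x^kW$ times a cutoff in $s$, and use $|\D_x^l(U,\rho)|\le C_lw^{-1-l}$. This gives
$$
\|\D_x^{k+1}W\|_{k+1}\le C_k\Big(\|\D_x^k(F,G)\|_k+\sum_{i\le k}w_0^{-2-k+i}\|\D_x^iW\|_k\Big).
$$
By induction from \eqref{sup}, $\|\D_x^kW\|_k\lesssim\e^{-N}e^{s_0/2}w_0^{-Mk}$, with $N$ independent of $k$. The equations then bound $\D_s\D_x^kW$ in $L^2$. The one-dimensional Sobolev inequalities in $s$ and in $x$ give the same bound for $\D_x^kW$ pointwise, with one more fixed power of $\e^{-1}$. The remaining derivatives in $s$ are read off from \eqref{lin-SW}.
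\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-linear}]
The equations for $(\dot q,\dot g)$ decouple. Set
$$
\dot g=n^{-1}\big(\Pi\av{e^{j^0}R_2}_I-\D_sR_5\big),
$$
and solve $(\D_s+v^0\D_x)\dot q=R_2-\dot g$ by Lemma \ref{lem-transport}. Since $\D_se^{j^0}+\D_x(v^0e^{j^0})=0$, we get $\D_s\Pi\av{e^{j^0}\dot q}_I=\D_sR_5$. The fifth equation follows by integration from $-\infty$.

For a given $\dot P$, the first and third equations are
\begin{equation}\label{lin-labels}
\begin{aligned}
(\D_s+v^0\D_x)(e^{-j^0}\dot v)&=e^{-j^0}(R_1-\D_x\dot P),\\
(\D_s+v^0\D_x)\dot j&=R_3-\dot v\,\D_xj^0-\D_x\dot v .
\end{aligned}
\end{equation}
Lemma \ref{lem-transport} solves them for all labels. It remains to choose $\dot P$ so that the fourth equation holds.

The coefficients of \eqref{lin-labels} do not depend on $a$ within $I_\pm$. The averages of $\dot v$ and $\dot j$ over $I_\pm$, with weight $m$, therefore solve the linearization of the two-stream system
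\begin{equation}\label{two}
\D_sv_\pm+v_\pm\D_xv_\pm+\D_xP=0,\qquad \D_s\alpha_\pm+\D_x(\alpha_\pm v_\pm)=0
\end{equation}
at $v_\pm=V_\pm$, $\alpha_\pm=n\theta_\pm$, with known sources. Here $\dot\alpha_\pm/\alpha_\pm$ is the average of $\dot j$. Decaying solutions of these transport equations are unique. So it is enough to find a solution of the linearization of \eqref{two}, including $\dot P$, that satisfies the fourth equation.

In \eqref{two} we change to the unknowns
$$
n=\alpha_++\alpha_-,\quad \lambda=\frac{\alpha_+v_++\alpha_-v_-}{n},\quad U=v_++v_--\lambda,\quad \rho=(v_+-\lambda)(\lambda-v_-).
$$
By \eqref{identities}, these have their previous meaning on our solution, and $n,\lambda$ are constant on it. The change of unknowns is a diffeomorphism where $\alpha_\pm>0$ and $v_+>v_-$. On our solution $\alpha_\pm$ and $v_+-v_-$ are bounded below, so all the coefficients that it introduces lie in $\e^{-N}\cS$. We have
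$$
\textstyle\sum_\pm\alpha_\pm v_\pm^2=n(\lambda^2+\rho),\qquad v_+^2+v_-^2=U^2+\lambda^2+2\rho,\qquad v_+v_-=\lambda U-\rho .
$$
With these identities, \eqref{two} becomes
$$
n_s+(n\lambda)_x=0,\quad \lambda_s+(\rho+P)_x\equiv0,\quad U_s+UU_x+P_x\equiv0,\quad \rho_s+(\rho U)_x\equiv0,
$$
where $\equiv$ means equality up to a linear combination of $n_x$ and $\lambda_x$ with smooth coefficients. After linearization, these extra terms involve only $\dot n_x$ and $\dot\lambda_x$.

The fourth equation says that $n\dot\lambda+\lambda\dot n=R_4+c(s,y)$ for some function $c$. The linearized equation for $n$ now gives $\dot n$ by integration in $s$, independently of $c$. Hence $\dot n_x$ and $\dot\lambda_x$ are known. The linearized equation for $\lambda$ reads
$$
n^{-1}\D_sc+\D_x(\dot\rho+\dot P)=K,
$$
with a known $K\in\e^{-N}\cS_0$. We take $c=n\int_{-\infty}^s\Pi K$ and $\dot P=-\dot\rho+\D_x^{-1}K$. The last two equations then form the system \eqref{lin-SW} with known sources, and Lemma \ref{lem-elliptic} completes the proof.
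\end{proof}

\section{Circular flows and material sheets}\label{sec-sheets}

We now return to the Navier--Stokes equations. Fix a circular flow and a time $t_*$ as in Theorem \ref{theo-growth}, and write $B=B^\nu$. After a reflection in $\theta$, we may assume that $B^0(t_*,1)>0$. The Prandtl profile is the bounded solution $u_P$ of
$$
\D_tu_P-\D_Y^2u_P=a_1(t,1),\qquad u_P|_{Y=0}=0,\qquad u_P|_{t=0}=a_0(1).
$$
It tends to $B^0(t,1)$ as $Y\to\infty$. We recall the following standard fact.

\begin{lemma}\label{lem-base}
The circular flow satisfies \eqref{expansion} with $\gamma=1$, and $B(t,1-\delta Y)\to u_P(t,Y)$ in $C^\infty_{\rm loc}((0,T)\times(0,\infty))$.
\end{lemma}

\begin{proof}
The function $B/r$ solves $\D_t\phi-\nu(\D_r^2+\frac3r\D_r)\phi=a_1$, the heat equation in the four-dimensional ball. Let $\chi_0$ be a cutoff equal to $1$ near $r=1$ and to $0$ near $r=0$. The function
$$
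B^0/r+\chi_0(r)\big(u_P(t,(1-r)/\delta)-B^0(t,1)\big)
$$
has the same initial and boundary values, and solves the equation up to $O(\delta t^{-1/2})$. By the maximum principle it differs from $B/r$ by $O(\delta)$. Interior parabolic estimates in $(t,Y)$ give the convergence of all derivatives.
\end{proof}

Since $u_P(t_*,\cdot)$ goes from $0$ to a positive limit, there is $Y_0>0$ at which both $u_P$ and $\D_Yu_P$ are positive. We set $r_0=1-\delta Y_0$. By the lemma,
$$
k_0=B(t_*,r_0)/r_0\qquad\mbox{and}\qquad k_1=-\delta\,\D_rB(t_*,r_0)
$$
have positive limits. Let $1/L$ and $1/\mu$ be the integer parts of $(\kappa^3\delta)^{-1}$ and $(\kappa^4\delta)^{-1}$. Our solution will have period $2\pi L$ in $\theta$ and $2\pi\mu$ in $z$.

We describe it by material sheets $z=\mu Z(t,r,\theta,a)$. From here on, $\nabla$ and $\dv$ act in the cross-section at fixed $a$. Given a horizontal velocity $\bv$ and a scalar $j$, both even in $a$, define
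\begin{gather*}
J=me^j,\qquad Z=\int_0^a(J+1-\av J)\,da',\qquad D=\D_t+\bv\cdot\nabla,\qquad W=\mu DZ,\\
\tilde\nabla=\nabla-J^{-1}(\nabla Z)\D_a,\qquad \tilde\Delta=\tilde\nabla\cdot\tilde\nabla+\mu^{-2}(J^{-1}\D_a)^2,\\
Q=-\mu\int_0^aJ(DW-\nu\tilde\Delta W)\,da',\qquad \cE=\nu\tilde\Delta\bv-\tilde\nabla Q .
\end{gather*}
The functions $Z-a$ and $W$ are odd and periodic in $a$, so $Q$ and $\cE$ are even and periodic. Consider the system
\begin{equation}\label{sheet}
D\bv+\nabla\mathsf P=f^0+\cE,\qquad Dj+\dv\bv=0,\qquad \av J=1,
\end{equation}
with $\mathsf P$ independent of $a$. The circular flow solves it, with $\bv=Be_\theta$, $j=0$ and $\D_r\mathsf P=B^2/r$.

By an \emph{approximate solution} of \eqref{sheet} on $t\le t_\nu$ we mean a family with the following three properties. First, $(\bv,j,\nabla\mathsf P)$ differs from the circular flow only on a compact subset of $\{t>t_*/2,\ |r-r_0|<\delta Y_0/2\}$. Second, on that set $\bv$, $e^{\pm j}$ and each of their derivatives are bounded by a power of $\nu^{-1}$. Third, \eqref{sheet} holds up to negligible errors.

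\begin{lemma}\label{lem-sheets}
Given an approximate solution of \eqref{sheet}, there are a negligible family $f^\nu\in\mathfrak F$ and a solution $\bu^\nu$ of \eqref{NS} with force $f^0+f^\nu$, smooth for $0<t\le t_\nu$, such that
$$
\bu^\nu(t,r,\theta,\mu Z)-(\bv+We_z)\quad\mbox{is negligible.}
$$
This solution equals $Be_\theta$ if $t\le t_*/2$ or $|r-r_0|\ge\delta Y_0/2$.
\end{lemma}

\begin{proof}
The difference $\D_aZ-J$ is negligible, and $J$ is bounded below by a power of $\nu$. So $a\mapsto Z$ is a diffeomorphism of $\TT$, and each derivative of it or of its inverse is bounded by a power of $\nu^{-1}$. Define a velocity $\bu$ and a pressure by giving them the values $\bv+We_z$ and $\mathsf P+Q$ at $z=\mu Z$.

In the variable $a$, the material derivative along $\bu$ is exactly $D$. Up to negligible errors, the horizontal gradient is $\tilde\nabla$, the derivative $\D_z$ is $(\mu J)^{-1}\D_a$, and the Laplacian is $\tilde\Delta$. With such errors, the horizontal momentum equation is thus the first equation of \eqref{sheet}, and the axial one is the definition of $Q$. The divergence $e$ of $\bu$ equals, up to a negligible error,
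$$
\dv\bv-J^{-1}\nabla Z\cdot\D_a\bv+J^{-1}(DJ+\D_a\bv\cdot\nabla Z)=\dv\bv+Dj .
$$
So $e$ is negligible.

Write $e=e_0(t,r)+e_1(t,r,\theta)+e_2$, where $e_1$ has zero mean in $\theta$ and $e_2$ has zero mean in $z$. The field
$$
\Big(\frac1r\int_0^re_0\,r'dr'\Big)e_r+r(\D_\theta^{-1}e_1)\,e_\theta+(\D_z^{-1}e_2)\,e_z
$$
is negligible and has divergence $e$. It vanishes for $|r-r_0|\ge\delta Y_0/2$, because $\int_\Omega e=0$. Subtracting it from $\bu$ gives $\bu^\nu$. We define $f^\nu$ to be the error in the momentum equation, and extend it beyond $t_\nu$ by Seeley's operator.
\end{proof}

\section{Centrifugal instability}\label{sec-streaks}

In this section we create the two streams. Let $\eta$ be a positive power of $\nu$ with $\eta^2\ge\kappa$. We look for an axisymmetric approximate solution of the form
\begin{equation}\label{scale1}
\begin{gathered}
t=t_*+\delta^{1/2}\hat\tau,\qquad r=r_0+\eta\delta\hat y,\\
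\bv=\eta^2\delta^{1/2}\hat q\,e_r+(B+\eta^2\hat v)e_\theta,\qquad j=\eta\hat\jmath,\qquad \D_r\mathsf P=B^2/r+\eta^2\hat g .
\end{gathered}
\end{equation}
Let $\sigma=\sqrt{2k_0k_1}$. Let $\cK$ be the class of smooth families of functions of $(\hat\tau,\hat y,a)\in[-\Lambda^2,1]\times\RR\times\TT$ that are even in $a$, vanish for $|\hat y|\ge1$, and satisfy $|\D^\alpha F|\lesssim e^{\sigma\hat\tau}$ for all $\alpha$. Let $\cK'$ be the subclass of those that are independent of $a$ on each of $I_\pm$, and put $\cG=\cK'+\kappa\cK$.

Fix $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=1$. Fix also a smooth even function $h(a)$ with $|h|\le1$, $h(a+\pi)=-h(a)$, and $h=1$ on $I_+$. Note that $\av{mh}=0$.

\begin{proposition}\label{prop-streaks}
There is an axisymmetric approximate solution of \eqref{sheet} on $t\le t_*+\delta^{1/2}$ for which $\av{J\bv\cdot e_r}$ is negligible. For $|\hat\tau|\le1$ it is given by \eqref{scale1}, with
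$$
\hat X=(\hat q,\hat v,\hat\jmath,\hat g)\in\cG,\qquad \hat v-\chi(\hat y)e^{\sigma\hat\tau}h(a)\in\eta\,\cG .
$$
\end{proposition}

\begin{proof}
We replace $\av J=1$ by $\av{J\hat q}=0$. With $\hat D=\delta^{1/2}D=\D_{\hat\tau}+\eta\hat q\D_{\hat y}$, the system becomes
\begin{align*}
\hat D\hat q-(2B\hat v+\eta^2\hat v^2)/r+\hat g&=\eta^{-2}\,\cE\cdot e_r,\\
\hat D\hat v+\delta\big(\D_rB+(B+\eta^2\hat v)/r\big)\hat q&=\delta^{1/2}\nu\,\tilde\Delta(\hat ve_\theta)\cdot e_\theta,\\
\hat D\hat\jmath+\D_{\hat y}\hat q+\eta\delta\hat q/r&=0,\\
\av{me^{\eta\hat\jmath}\hat q}&=0 .
\end{align*}
We count the powers of $\kappa$ on the right. Each factor $J^{-1}=\kappa^{-1}(\kappa/m)e^{-j}$ costs $\kappa^{-1}$. Thus $\tilde\nabla$ costs $(\kappa\eta\delta)^{-1}$, and $\nu\tilde\Delta$ costs $\nu(\mu\kappa)^{-2}\approx\kappa^{-10}$, which is less than the cost $\delta^{-1/2}$ of $D$. The viscous terms are therefore of size $\delta^{1/2}\kappa^{-10}=\kappa^{15}$. The function $Q$ is of size $\mu^2/\delta$, and $\eta^{-2}\tilde\nabla Q$ is of size $\kappa^7\eta^{-3}$. Both $\kappa^{15}$ and $\kappa^7\eta^{-3}$ are smaller than $\eta\kappa$. On the left, $B/r-k_0$ and $\delta\D_rB+k_1$ are $\lesssim\eta$ with all derivatives, by Lemma \ref{lem-base}.

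The system thus has the form $\hat\cL\hat X+\eta\cN(\hat X)=0$, where
$$
\hat\cL\hat X=\big(\D_{\hat\tau}\hat q-2k_0\hat v+\hat g,\quad \D_{\hat\tau}\hat v-k_1\hat q,\quad \D_{\hat\tau}\hat\jmath+\D_{\hat y}\hat q,\quad \av{m\hat q}\big).
$$
The terms of $\cN$ that come from the left-hand sides preserve $\cK'$, and the others carry a factor $\kappa$. Hence $\cN(0)=0$, and
\begin{equation}\label{lip1}
\cN(\hat X+\hat X')-\cN(\hat X)\in\eta^i\cG\qquad\mbox{if }\hat X\in\cG,\quad \hat X'\in\eta^i\cG,\quad i\ge0 .
\end{equation}

We claim that $\hat\cL\hat X=R$ is solvable in $\cG$ whenever $R\in\cG$ and $R_4$ is independent of $a$. Take first the averages with weight $m$. The fourth equation gives $\av{m\hat q}$, the second gives $\av{m\hat v}$ by integration, and the first gives $\hat g$. The deviations of $(\hat q,\hat v)$ from their averages solve, for each $(\hat y,a)$, a linear differential system with constant coefficients and eigenvalues $\pm\sigma$. We solve it with zero data at $\hat\tau=-\Lambda^2$, which loses a factor $C\Lambda^2$. Finally we integrate the third equation. Each step preserves $\cK$ and $\cK'$, and the claim follows.

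The family
$$
\hat X_0=e^{\sigma\hat\tau}h(a)\,\big(\sigma\chi/k_1,\ \chi,\ -\chi'/k_1,\ 0\big)\in\cK'
$$
satisfies $\hat\cL\hat X_0=0$, so its error is in $\eta\cG$. By the claim and \eqref{lip1}, we find successively $\hat X_i\in\eta^i\cG$ such that the error of $\hat X_0+\dots+\hat X_i$ is in $\eta^{i+1}\cG$.

We sum this series up to an index $i(\nu)\to\infty$. The index is chosen to grow so slowly that, for every $i\le i(\nu)$, the first $i$ seminorms of $\eta^{-i}\hat X_i$ are at most $\eta^{-1/2}$. For each fixed $i$, the sum $\hat X$ then differs from the $i$-th partial sum by an element of $\eta^{i+1}\cG$. Its error is therefore negligible.

Multiply $\hat X$ by a cutoff in $\hat\tau$ that equals $1$ for $\hat\tau\ge-\Lambda^2/2$ and vanishes near $-\Lambda^2$. The new error is negligible, since $e^{-\sigma\Lambda^2/2}$ is smaller than any power of $\nu$. Averaging the continuity equation shows that $\D_t\av J+r^{-1}\D_r(r\av{J\bv\cdot e_r})$ is negligible. Since $\av J=1$ initially, $\av J-1$ is negligible as well.
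\end{proof}

\section{No bounded boundary layer expansions}\label{sec-growth}

We now prove Theorem \ref{theo-growth}, by placing the wave of Section \ref{sec-wave} on the streams of Section \ref{sec-streaks}.

\medskip\noindent
{\bf Matching the two streams.} Evaluate the solution of Proposition \ref{prop-streaks} at $(t_*,r_0)$, and discard the parts of $\hat v$ and $\hat\jmath$ that lie in $\kappa\cK$. We obtain an angular velocity $\omega^\infty(a)$ and a function $j^\infty(a)$, both constant on $I_\pm$, with
$$
|\D_a^l(\omega^\infty-k_0-\eta^2h/r_0)|\lesssim\eta^3,\qquad |\D_a^lj^\infty|\lesssim\eta,\qquad l\ge0 .
$$
Define $\alpha^\infty_\pm$ and $\beta_\pm$ by the formulas in \eqref{normal}. Then $\alpha_\pm^\infty\to\frac12$ and $\beta_\pm\to\pm1$. There are unique numbers $\omega$ and $A$ such that
$$
\beta(a):=(\omega^\infty(a)-\omega)/A
$$
equals $\beta_\pm$ on $I_\pm$. The number $\omega$ is bounded, $A/\eta^2\to1$, and $\beta\to h$ in $C^\infty$. So the assumptions of Section \ref{sec-linear} hold.

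\medskip\noindent
{\bf The rescaled system.} We set
\begin{gather*}
t=t_*+\frac LA\tau,\qquad \theta=\omega(t-t_*)+Lx,\qquad r=r_0+\frac L\kappa y,\qquad s=\tau-y^2,\\
\bv=Aq\,e_r+r(\omega+Av)e_\theta,\qquad \nabla\mathsf P=A^2\nabla P+\frac{A^2}{L}\,g\,e_r .
\end{gather*}
The last term is a gradient because $g$ depends only on $(t,r)$. The shift by $y^2$ will localize the wave in $r$. We use $(s,x,y,a)$ as independent variables, and write
$$
\D^\sharp=\D_y-2y\D_s,\qquad D^\sharp=\frac LAD=\D_s+v\D_x+\kappa q\D^\sharp .
$$
The first two equations of \eqref{sheet} become
\begin{equation}\label{full}
\begin{aligned}
D^\sharp v+\frac{\D_xP}{r^2}+\frac{2L}{Ar}\,q(\omega+Av)&=\frac{L}{A^2r}(f^0+\cE)\cdot e_\theta,\\
D^\sharp q+g+\kappa\D^\sharp P-\frac{Lr}{A^2}(\omega+Av)^2&=\frac L{A^2}\,\cE\cdot e_r,\\
D^\sharp j+\D_xv+(\kappa\D^\sharp+L/r)q&=0 .
\end{aligned}
\end{equation}
In place of $\av J=1$ we impose
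\begin{equation}\label{flux}
(1-\Pi)\av{Jv}+(\kappa\D^\sharp+L/r)\,\D_x^{-1}\av{Jq}=0,\qquad \Pi\av{Jq}=0 .
\end{equation}
Let $\cF(X)$ be the difference of the two sides of \eqref{full}--\eqref{flux}, with the term containing $f^0$ omitted. Then
\begin{equation}\label{split}
\cF=\cF_0+\kappa\cF_1 ,
\end{equation}
where $\cF_1(X)$ is obtained from $X$ and $e^{\pm j}$ by a fixed finite sequence of sums, products, derivatives, integrations in $a$, applications of $\Pi$ and $\D_x^{-1}$, and multiplications by elements of $\cS$.

To verify \eqref{split}, we again count powers of $\kappa$. We have $r=1+O(\delta)$ and $L/A^2\le C\kappa^{51}$, which accounts for the curvature terms. The viscous terms carry the factor $LA^{-2}\kappa^{-10}\le C\kappa^{41}$. The operator $D$ costs $A/L$, which exceeds the cost $\kappa^{-10}$ of $\nu\tilde\Delta$. So $Q$ carries the factor $(\mu A/L)^2$. Since $\tilde\nabla$ costs $(\kappa L)^{-1}$, the term $LA^{-2}\tilde\nabla Q$ carries the factor $\mu^2/(\kappa L^2)\approx\kappa$. Finally, $\av{JF}-\av{e^jF}_I$ is an integral over the labels where $m\le C\kappa$.

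Let $X^b$ be the solution of Proposition \ref{prop-streaks} in the present variables, with $P=0$. It is independent of $x$, and it satisfies \eqref{full}--\eqref{flux} up to negligible errors. On the region $-3\Lambda^2\le s\le0$, $|y|\le2\Lambda$, the difference $X^b-X^\infty$ is $\lesssim\kappa$ with all its derivatives. Indeed, at $(t_*,r_0)$ the components $v$ and $j$ differ from $\beta$ and $j^\infty$ only by the discarded terms. A unit change of $y$ changes $(1-r)/\delta$ by $O(\kappa^2)$ and $\hat y$ by $O(\kappa^2/\eta)$, and we have $\kappa^2/A\le C\kappa$. A unit change of $\tau$ changes $\hat\tau$ by $O(\kappa^{27})$. The components $q$ and $g$ are of size $\delta^{1/2}$ and $L/A^2$.

We multiply $X^b-X^\infty$ by a cutoff that equals $1$ for $s\ge-2\Lambda^2$ and $0$ for $s\le-3\Lambda^2$. This gives a family $\bar X\in X^\infty+\kappa\cS$ that agrees with $X^b$ for $s\ge-2\Lambda^2$.

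\medskip\noindent
{\bf The iteration.} We seek $X$ such that $\cF(X)-\cF(\bar X)$ is negligible, starting from $X_0=\bar X+X^0-X^\infty$. There is an absolute $N$ for which Proposition \ref{prop-linear} and the following two statements hold. First,
\begin{equation}\label{start}
\cF(X_0)-\cF(\bar X)\in\kappa\e^{-N}\cS_0 .
\end{equation}
This is because $\cF_0(X^0)=\cF_0(X^\infty)=0$, so that each remaining term contains a factor $\kappa$ and one of the decaying factors in \eqref{X0}. Second, let $\kappa\le\vartheta\le\kappa^{1/2}$ and $0<\vartheta'\le\vartheta$. If $X\in X^0+\vartheta\cS$ and $X'\in\vartheta'\cS_0$, then
\begin{equation}\label{step}
\cF(X+X')-\cF(X)-\cL X'\in\vartheta\vartheta'\e^{-N}\cS_0 .
\end{equation}
This follows from \eqref{split}, \eqref{X0} and Taylor's formula for the exponential. The number $N$ depends only on $M$ and on the finitely many operations in $\cF$. In particular it does not depend on the powers that define $\e$ and $\eta$, and we may now fix
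\begin{equation}\label{choice}
\e=\kappa^{1/(8N)},\qquad \eta=\e^{1/20}.
\end{equation}

Put $\vartheta=\kappa\e^{-2N}=\kappa^{3/4}$. Suppose that $X_i\in X_0+\vartheta\cS_0$ and that
$$
R^{(i)}:=\cF(X_i)-\cF(\bar X)\in\kappa^{1+i/2}\e^{-N}\cS_0 .
$$
This holds for $i=0$ by \eqref{start}. By the form of \eqref{flux}, the last two components of $R^{(i)}$ have the properties required in Proposition \ref{prop-linear}. So there is $X_i'\in\kappa^{i/2}\vartheta\cS_0$ with $\cL X_i'=-R^{(i)}$. Set $X_{i+1}=X_i+X_i'$. By \eqref{step},
$$
R^{(i+1)}\in\kappa^{i/2}\vartheta^2\e^{-N}\cS_0=\kappa^{1+(i+1)/2}\e^{-N}\cS_0 ,
$$
and the induction continues. Summing up to a slowly growing index, as in Section \ref{sec-streaks}, we obtain
\begin{equation}\label{final}
X\in X_0+\kappa^{3/4}\cS_0\qquad\mbox{with}\qquad\cF(X)-\cF(\bar X)\ \mbox{ negligible.}
\end{equation}

\medskip\noindent
{\bf Return to the pipe.} Let $\chi_1(s)$ be a cutoff equal to $1$ for $s\ge-\Lambda^2/2$ and to $0$ for $s\le-\Lambda^2$. Consider
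$$
X^b+\chi_1(s)(X-\bar X)\qquad\mbox{for }\tau\le-\e,\quad\mbox{that is, for }t\le t_\nu:=t_*-\e L/A .
$$
For these times $s\le-\e$, and the added term is supported in $|y|\le\Lambda$, $\tau\ge-\Lambda^2$. It therefore extends by zero to the whole cross-section and to all earlier times. It is periodic in $\theta$ because $1/L$ is an integer. Where $\chi_1\neq1$, the difference $X-\bar X\in\e^{-N}\cS_0$ is negligible, thanks to the factor $e^{s/2}$. Since $\cF$ is local in $(s,y)$, the equations \eqref{full}--\eqref{flux} hold up to negligible errors.

Multiply the last equation of \eqref{full} by $J$ and average in $a$. We find that
$$
\D_s\av J+\D_x\av{Jv}+(\kappa\D^\sharp+L/r)\av{Jq}
$$
is negligible. By \eqref{flux}, so is $\D_s\av J$. Integrating from $s=-\Lambda^2$, where the family equals $X^b$, we see that $\av J-1$ is negligible. We thus have an approximate solution of \eqref{sheet}, and Lemma \ref{lem-sheets} provides $f^\nu$ and $\bu^\nu$.

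\medskip\noindent
{\bf The lower bound.} Take $t=t_\nu$, $y=0$ and $a=0$, so that $s=-\e$. Choose $x$ as in the last assertion of Proposition \ref{prop-wave}. Since $\beta_+\to1$, formula \eqref{def-V} and Lemma \ref{lem-V} give $v^0\ge c\e^{-1/5}$ at this point. By \eqref{final} and \eqref{choice}, at the corresponding point of the pipe,
$$
|\bu^\nu|\ge cA\e^{-1/5}-C\ge c'\e^{-1/10}.
$$
Define $\gamma_0$ by $\e^{1/10}=\nu^{3\gamma_0}$. It is an absolute constant.

All the scales in the construction are comparable to absolute powers of $\nu$. Hence the first derivatives of $\bu^\nu$ in space and time are bounded by $\nu^{-C_1}$ for $t\ge t_*/2$ and $|r-r_0|\le\delta Y_0/2$, with an absolute $C_1\ge1$. It follows that $|\bu^\nu|\ge c\nu^{-3\gamma_0}$ on a subset of $(0,t_\nu)\times\Omega$ of measure at least $c\nu^{4C_1}$. With $p_0=4C_1/\gamma_0$ we obtain
$$
\|\bu^\nu\|_{L^{p_0}((0,t_\nu)\times\Omega)}\ge c\,\nu^{-2\gamma_0}.
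$$
This proves Theorem \ref{theo-growth}.\qed

\section{No inviscid limit in $L^p$}

It remains to pass to a force that does not depend on $\nu$, and so to prove Theorem \ref{theo-limit}. We use three classical facts about \eqref{NS} at fixed $\nu$; see \cite{So,TNS}. Let $f\in\mathfrak F$, and suppose that there is a strong solution on $[0,t_1]$ with zero initial data, that is, a solution in $L^\infty_tH^1\cap L^2_tH^2$. First, this solution is smooth. Second, every Leray--Hopf solution coincides with it on $[0,t_1]$. Third, every force close enough to $f$ in $L^2_tL^2$ also has a strong solution on $[0,t_1]$, which depends continuously on the force in $L^\infty_tH^1$.

For an integer $k>1/T$, let $\mathcal O_k$ be the set of $f\in\mathfrak F$ for which there are $\nu<1/k$, $t_1<1/k$, and a strong solution on $[0,t_1]$ with zero initial data, such that
$$
\nu^{\gamma_0}\|\bu^\nu\|_{L^{p_0}((0,t_1)\times\Omega)}>k .
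$$
The set $\mathcal O_k$ is open. This follows from the third fact, since the $L^{p_0}$ norm is lower semicontinuous under convergence in $L^2$.

To see that $\mathcal O_k$ is dense, let $f\in\mathfrak F$. As $f$ vanishes to infinite order at $t=0$, it is a limit in $\mathfrak F$ of forces that vanish near $t=0$. So we may assume that $f=0$ on $[0,t_0]$ for some $t_0\in(0,1/k)$. Let $t_*=t_0/2$. Choose $\psi\in C_c^\infty(0,t_0)$ with $\psi(t_*)\ne0$, as small in $C^\infty$ as we wish. The force $f^0=\psi'(t)\,re_\theta$ generates from rest a circular flow with $B^0(t_*,1)=\psi(t_*)\neq0$. Let $f^\nu$ be given by Theorem \ref{theo-growth}. On $[0,t_\nu]$ the force $f+f^0+f^\nu$ equals $f^0+f^\nu$, so it belongs to $\mathcal O_k$ for small $\nu$. Since $f^\nu\to0$ in $\mathfrak F$, the density follows.

By Baire's theorem, $\bigcap_k\mathcal O_k$ is a dense $G_\delta$ subset of $\mathfrak F$. Let $f$ belong to it. There are then $\nu_k\to0$ and $t_k\to0$ such that every Leray--Hopf solution with viscosity $\nu_k$ is smooth on $[0,t_k]$ and satisfies
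$$
\nu_k^{\gamma_0}\|\bu^{\nu_k}\|_{L^{p_0}((0,t_k)\times\Omega)}>k .
$$
This gives the conclusion for $p=p_0$ and every $T'>0$. H\"older's inequality gives it for $p>p_0$, and Theorem \ref{theo-limit} is proved.\qed

\end{document}
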